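\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\spl}{\mathrm{sp}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\ine}{\mathrm{in}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Roth's theorem fails in the squares]{Normal factorizations and the failure of Roth's theorem in the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q(N)$ be the largest size of a subset of $\{1^2,2^2,\dots,N^2\}$ with no three-term arithmetic progression. Gyarmati and Ruzsa proved that $Q(N)\gg N/\sqrt{\log\log N}$ and asked whether $Q(N)=o(N)$. We show that the answer is negative: $Q(N)/N$ tends to a positive limit. More generally, for every equation $ax^2+by^2=cz^2$ with $a,b,c\in\N$, and for all ternary quadratic equations outside one explicit family, we prove the following.
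\begin{itemize}
\item After a set of arbitrarily small density is removed from $\N$, the remaining solutions are dilates of finitely many triples.
\item Some set of positive lower density contains no nontrivial solution, and the extremal density in $\{1,\dots,N\}$ converges.
\item A normal set without nontrivial solutions exists if and only if a set of multiplicative density at least $\frac12$ without nontrivial solutions exists.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

By Roth's theorem \cite{Ro53}, every set of positive upper density in $\N=\{1,2,\dots\}$ contains a nontrivial solution of $x+y=2z$. The squares also contain many three-term progressions, such as $1,25,49$. One may therefore ask whether every set of positive upper density contains a nontrivial solution of
\begin{equation}\label{GR}
x^2+y^2=2z^2.
\end{equation}
Let $Q(N)$ denote the largest size of a subset of $\{1,\dots,N\}$ with no such solution. Gyarmati and Ruzsa \cite{GR12} proved that
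\[
Q(N)\gg \frac N{\sqrt{\log\log N}}
\]
and posed the problem of deciding whether $Q(N)=o(N)$. They also conjectured that \eqref{GR} is partition regular.

Later work pointed towards a positive answer. Browning and Prendiville \cite{BP17} proved the analogue of Roth's theorem for $c_1x_1^2+\dots+c_sx_s^2=0$ when $\sum c_i=0$ and $s\ge5$. In three variables, Frantzikinakis, Klurman and Moreira \cite{FKM25,FKM24} found two of the three entries of a solution in every set of positive \emph{multiplicative} density, for a large class of equations. Leng \cite{Le26} has given an analytic proof of the two-color theorem for Pythagorean triples. The survey \cite[Section 1]{Fr24} records the possibility that \eqref{GR} is regular for the ordinary density. We show that it is not.

Our results are related to the work of Bergelson, Downarowicz and Misiurewicz \cite{BDM20}. They show that a typical sequence is normal along any sequence of averaging sets for which the deviation probabilities are summable \cite[Theorem 4.2]{BDM20}. A similar statement holds for the exponents in the prime factorization of an integer, with long initial segments of the primes as averaging sets. In Section \ref{nor} we follow them in comparing additive with multiplicative largeness. These notions are in general unrelated \cite[Theorem 7.1]{BDM20}, yet a normal set contains a dilate of every finite pattern that is forced by multiplicative density $\frac12$ \cite[Theorem 7.28]{BDM20}. For quadratic equations we obtain a converse of this transfer.

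Here is an outline of the argument for \eqref{GR}. Every solution has the form $(kx,ky,kz)$ with $x,y,z$ coprime. Then $x$ and $y$ have no prime factor $\equiv5\pmod 8$, and $z$ has no prime factor $\equiv7\pmod8$. Suppose that each of $kx,ky,kz$ has about the expected number of prime factors in these two classes, up to every large bound. Comparing the three numbers, we see that $z$ has very few prime factors $\equiv5$, and that $x$ and $y$ have very few prime factors $\equiv7$. Such triples are rare enough for the sum of $1/z$ over them to converge, whereas the sum over all coprime solutions diverges. A typical integer thus lies in only boundedly many solutions made of typical integers, on average.

The use of prime factors modulo $8$, followed by a sieve, is due to Gyarmati and Ruzsa. They prescribe the exact value of an additive function, which costs the factor $\sqrt{\log\log N}$. We prescribe approximate values at all scales, which costs only a small proportion of the integers. The normal behavior of prime factors at all scales goes back to Erd\H os \cite{Er46}, and its use in counting arguments is familiar from the theory of divisors \cite{HT88}.\footnote{We also recall a restriction of this kind in work of W.~Sawin on a question of Erd\H os and Graham about averages of two unit fractions. This attribution is from memory. We claim no novelty for the positive density statement in the case of the equation $1/x+1/y=2/z$.}

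The paper is organized as follows.

\smallskip
$\bullet$ Section \ref{pre} introduces the class of \emph{non-exceptional} ternary quadratic forms, which includes every $ax^2+by^2-cz^2$ with $a,b,c\in\N$, and collects the estimates that we need.

\smallskip
$\bullet$ In Section \ref{fac} we show that most integers have a factorization which is normal at all large scales.

\smallskip
$\bullet$ Section \ref{rem} contains the main result, Theorem \ref{removal}. For a non-exceptional form, a set of arbitrarily small density meets all solutions except the dilates of finitely many triples.

\smallskip
$\bullet$ In Section \ref{den} we deduce that $Q(N)\sim\alpha N$ with $\alpha>0$, together with the corresponding statement for every non-exceptional form.

\smallskip
$\bullet$ Section \ref{nor} proves the converse transfer principle. In particular:
\begin{itemize}
\item[--] some normal set contains no solution of $x^2+y^2=4z^2$, although every normal set contains solutions of every equation $ix+jy=kz$ with $i,j,k\in\N$ \cite[Corollary 7.19]{BDM20};
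\item[--] some set which is normal for the coin of bias $\frac13$ contains no Pythagorean triple.
\end{itemize}

\smallskip
We do not compute $\alpha$, and our results do not decide the partition conjecture of Gyarmati and Ruzsa.

\section{Preliminaries}\label{pre}

We write $[N]=\{1,\dots,N\}$. The letter $p$ denotes a prime, $v_p(n)$ is the exponent of $p$ in $n$, and $P^+(n)$ is the largest prime factor of $n$, with $P^+(1)=1$. An integer $n\in\N$ is \emph{$H$-smooth} if $P^+(n)\le H$.

\subsection{Conics}
Fix a nondegenerate quadratic form $F\in\Z[x_1,x_2,x_3]$. Implied constants may depend on $F$.

\begin{defn}
A \emph{solution} is a triple $(x_1,x_2,x_3)\in\N^3$, with entries not all equal, at which $F$ vanishes. Its \emph{height} is $\max_ix_i/\gcd(x_1,x_2,x_3)$. It is \emph{primitive} if $\gcd(x_1,x_2,x_3)=1$. A set $A\subset\N$ is \emph{free} if no solution has all its entries in $A$.
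\end{defn}

\begin{defn}
Let $\Delta_i$ be the discriminant of the binary form obtained from $F$ by setting $x_i=0$. We call $F$ \emph{exceptional} if
\[
\Q(\sqrt{\Delta_1})=\Q(\sqrt{\Delta_2})=\Q(\sqrt{\Delta_3})\ne\Q.
\]
\end{defn}

For $F=ax_1^2+bx_2^2-cx_3^2$ with $a,b,c\in\N$, the discriminants are $4bc$, $4ac$ and $-4ab$. Their signs differ, so $F$ is not exceptional.

All our results are trivial if there are no solutions, so we assume that one exists. The smooth conic $F=0$ then has a rational point. Hence it is the image of $\mathbb P^1$ under an isomorphism defined over $\Q$, given by three binary quadratic forms $G_1,G_2,G_3\in\Z[m,n]$. For $v=(m,n)$ put $\|v\|=\max(|m|,|n|)$.

\begin{lem}\label{param}
There is $D\in\N$ such that every primitive solution can be written as
\[
x_i=|G_i(v)|/g\qquad(i=1,2,3),
\]
where $v\in\Z^2$ has coprime coordinates and $g\mid D$. Its height is $\asymp\|v\|^2$. The form $G_i$ has a double zero if and only if $\Delta_i=0$, and otherwise its zeros generate the field $\Q(\sqrt{\Delta_i})$.
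\end{lem}

\begin{proof}
The $G_i$ are linearly independent, since the conic is not contained in a line. Let $D$ be the absolute value of the determinant of their coefficients. Then $Dm^2$ and $Dn^2$ are integer combinations of the $G_i$. So $\gcd_iG_i(v)$ divides $D$ when $m,n$ are coprime, and $\max_i|G_i(v)|\asymp\|v\|^2$. Finally, the isomorphism carries the zeros of $G_i$ to the points where the conic meets the line $x_i=0$.
\end{proof}

Choose one such $v$ for each primitive solution. We say that this solution, and each of its dilates, has \emph{rank} $t$ if $2^{t-1}<\|v\|\le2^t$. A solution of rank $t$ has height $\asymp4^t$. Consequently, for every $N$ there is an integer $T$ with $4^T\asymp N$ such that
\begin{equation}\label{range}
t\le T\quad\text{and}\quad k\le4^{T-t}
\end{equation}
whenever $(x_1,x_2,x_3)$ is a primitive solution of rank $t$ and all $kx_i$ are at most $N$.

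\subsection{Types of primes}\label{types}
In this subsection $\Delta_1\Delta_2\Delta_3\ne0$. Let $s\in\{0,1,2,3\}$ be the number of pairs among $G_1,G_2,G_3$ that have a common zero. Two of these forms are never proportional, so a common zero is rational.

Discard the finitely many primes which divide $2D$, one of the $\Delta_i$, the discriminant of some $G_i$, or a nonzero resultant of two of the $G_i$. The \emph{type} of a remaining prime is the triple of Legendre symbols
\[
\tau(p)=\Bigl(\bigl(\tfrac{\Delta_1}p\bigr),\bigl(\tfrac{\Delta_2}p\bigr),\bigl(\tfrac{\Delta_3}p\bigr)\Bigr)\in\{1,-1\}^3.
\]
The form $G_i$ has two zeros in $\mathbb P^1(\mathbb F_p)$ if $\tau_i(p)=1$, and none otherwise. The three forms remain linearly independent modulo $p$. Hence no point of $\mathbb P^1(\mathbb F_p)$ is a zero of all three, and exactly $s$ points are zeros of two of them.

Let $\cP_\tau$ be the set of primes of type $\tau$. Up to finitely many elements, it consists of the primes in certain residue classes to a fixed modulus. By Mertens' theorem for progressions there are numbers $\rho_\tau\ge0$, with sum $1$, such that
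\begin{equation}\label{mertens}
\sum_{p\in\cP_\tau,\ p\le y}\frac1p=\rho_\tau\log\log 3y+O(1)\qquad(y\ge1).
\end{equation}
We call the type $(1,1,1)$ \emph{split}, the type $(-1,-1,-1)$ \emph{inert}, and the other six types \emph{mixed}. The subscripts $\spl$, $\ine$, $\mix$ refer to these three classes. Thus $\rho_\spl+\rho_\mix+\rho_\ine=1$.

The next inequality is the only place where we use that $F$ is not exceptional.

\begin{lem}\label{gamma}
If $F$ is not exceptional, then
\[
\gamma:=\Bigl(\frac{31}8-\frac s4-3\log2\Bigr)\rho_\spl+2\rho_\mix>1.045.
\]
\end{lem}

\begin{proof}
We have $\frac{31}8-3\log2=1.7955\ldots$. If some $\Delta_i$ is a square, then $\rho_\ine=0$, and $\gamma\ge1.7955-0.75>1.045$.

Otherwise no $G_i$ has a rational zero, so $s=0$. Two of the quadratic fields $\Q(\sqrt{\Delta_i})$ are then distinct, which gives $\rho_\ine\le\frac14$. Hence $\gamma\ge\frac34\cdot1.79>1.3$.
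\end{proof}

\subsection{Mean values}
We use two classical estimates, both of which can be found in \cite[Chapter III.3]{Te15}. The Tur\'an--Kubilius inequality states that, for every additive function $f$,
\begin{equation}\label{TK}
\sum_{n\le N}\Bigl|f(n)-\sum_{p^a\le N}\frac{f(p^a)}{p^a}\Bigl(1-\frac1p\Bigr)\Bigr|^2\ll N\sum_{p^a\le N}\frac{|f(p^a)|^2}{p^a}.
\end{equation}
The second estimate states that, for every multiplicative $f\colon\N\to[0,1]$,
\begin{equation}\label{HR}
\sum_{k\le K}f(k)\ll K\exp\Bigl(-\sum_{p\le K}\frac{1-f(p)}p\Bigr).
\end{equation}
The implied constants are absolute. We also need a weighted form of Brun's pure sieve.

\begin{lem}\label{brun}
Let $t\ge2$ and $2\le y\le\exp(t^{0.98})$. For each $p\le y$, let $w_p\colon\Z^2\to[0,1]$ be periodic modulo $p$, with mean value $1-a_p$, where $a_p\le6/p$. Then
\[
\sum_{\|v\|\le2^t}\ \prod_{p\le y}w_p(v)\ll4^t\exp\Bigl(-\sum_{p\le y}a_p\Bigr).
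\]
\end{lem}

\begin{proof}
We may assume that $t$ is large, so that $\sum_pa_p\le6\log t$. Let $r=2\lceil50\log t\rceil$, and let $e_l$ denote the $l$th elementary symmetric function. For any numbers $b_p\in[0,1]$, the Bonferroni inequalities give
\[
\prod_p(1-b_p)\le\sum_{l\le r}(-1)^le_l(b)\le\prod_p(1-b_p)+e_{r+1}(b).
\]
Apply the left inequality to $b_p=1-w_p(v)$ and average over $\|v\|\le2^t$. If $q$ is a product of at most $r$ distinct primes $p\le y$, then $q\le y^r=2^{o(t)}$. By the Chinese remainder theorem, the average of $\prod_{p\mid q}(1-w_p(v))$ is $\prod_{p\mid q}a_p+O(q2^{-t})$.

Now apply the right inequality to $b_p=a_p$. We find that the average of $\prod_pw_p(v)$ is at most
\[
\prod_p(1-a_p)+e_{r+1}(a)+O(y^{2r}2^{-t}).
\]
Here
\[
e_{r+1}(a)\le\frac{(6\log t)^{r+1}}{(r+1)!}\le\Bigl(\frac{6e}{100}\Bigr)^{r+1}\le t^{-100}.
\]
Since $\exp(-\sum_pa_p)\ge t^{-6}$, both error terms are admissible.
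\end{proof}

\section{Normality of the prime factorization}\label{fac}

We keep the setting of Subsection \ref{types}. Put
\[
y_j=\exp(\exp(j^2)),\qquad\eta=10^{-5},
\]
and, for a nonzero integer $n$, let
\[
\Omega_\tau(n,j)=\sum_{p\in\cP_\tau,\ p\le y_j}v_p(n).
\]
This function is completely additive in $n$. We write $\Omega_\mix$ for the sum of $\Omega_\tau$ over the six mixed types.

\begin{defn}
An integer $n\in\N$ is \emph{abnormal at scale $j$} if $n\ge y_j$ and
\[
|\Omega_\tau(n,j)-\rho_\tau j^2|>\eta j^2\quad\text{for some type }\tau.
\]
\end{defn}

The scales $y_j$ are sparse enough for the deviation probabilities to be summable. This yields a finite form of the Borel--Cantelli argument.

\begin{thm}\label{BC}
For all $j_0,N\in\N$, the number of $n\le N$ which are abnormal at some scale $j\ge j_0$ is $O(N/j_0)$.
\end{thm}

\begin{proof}
If $N<y_j$, then no $n\le N$ is abnormal at scale $j$. If $N\ge y_j$, then \eqref{TK} and \eqref{mertens} give
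\[
\sum_{n\le N}\bigl(\Omega_\tau(n,j)-\rho_\tau j^2\bigr)^2\ll Nj^2
\]
for each of the eight types. So $O(N/j^2)$ integers $n\le N$ are abnormal at scale $j$. It remains to sum over $j\ge j_0$.
\end{proof}

\section{Removing the solutions of large height}\label{rem}

\begin{thm}\label{removal}
Suppose that $F$ is not exceptional. For every $\varepsilon>0$ there exist $H\in\N$ and $E\subset\N$ such that
\begin{enumerate}[(i)]
\item $|E\cap[N]|\le\varepsilon N$ for every $N\in\N$;
\item every solution of height greater than $H$ has an entry in $E$.
\end{enumerate}
\end{thm}

The main work is contained in the following count.

\begin{lem}\label{count}
Suppose that $F$ is not exceptional and $\Delta_1\Delta_2\Delta_3\ne0$. Let $N,T$ be as in \eqref{range}, let $3\le t\le T$, and put $j=\lfloor\sqrt{0.98\log t}\rfloor$. The number of solutions of rank $t$ in $[N]^3$ which have no entry abnormal at scale $j$ is
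\[
\ll Nt^{-1.01}\max\Bigl(1,\frac t{T-t+1}\Bigr)^{7/8}.
\]
\end{lem}

\begin{proof}
Put $y=y_j$, so that $y\le\exp(t^{0.98})$. We omit $j$ from the notation $\Omega_\tau(\cdot,j)$. Write a solution as $(kx_1,kx_2,kx_3)$, where $x_i=|G_i(v)|/g$ as in Lemma \ref{param}. The prime factors of $g$ have been discarded, so $\Omega_\tau(x_i)=\Omega_\tau(G_i(v))$.

We first dispose of the solutions in which some $x_i$ is smaller than $y$. For these, $|G_i(v)|\le Dy$. Since $G_i$ has nonzero discriminant, for fixed $n\ne0$ the polynomial $m\mapsto G_i(m,n)$ takes each value at most twice. There are therefore $O(2^ty)$ possible vectors $v$. By \eqref{range} they give $O(Ny2^{-t})=O(Nt^{-2})$ solutions.

In each remaining solution all entries are at least $y$, so
\begin{equation}\label{normal}
|\Omega_\tau(k)+\Omega_\tau(x_i)-\rho_\tau j^2|\le\eta j^2\qquad\text{for all }i\text{ and }\tau.
\end{equation}
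Let $G=G_1G_2G_3$. Summing \eqref{normal} over $i$ for the split type, we obtain
\begin{equation}\label{split}
3\Omega_\spl(k)+\Omega_\spl(G(v))\le3(\rho_\spl+\eta)j^2.
\end{equation}
For a mixed type $\tau$, choose $l$ with $\tau_l=-1$. The coordinates of $v$ are coprime, so no prime of type $\tau$ divides $G_l(v)$. Thus $\Omega_\tau(x_l)=0$. Comparing \eqref{normal} for $i$ and for $l$ gives $\Omega_\tau(x_i)\le2\eta j^2$ for the other two indices $i$. As there are six mixed types,
\begin{equation}\label{mixed}
\Omega_\mix(G(v))\le24\eta j^2.
\end{equation}

Let $\zeta=10^{-3}$. For $p\le y$ define
\[
w_p(v)=\begin{cases}
2^{-|\{i:\ p\mid G_i(v)\}|}&\text{if $p$ is split},\\
\zeta&\text{if $p$ is mixed and $p\mid G(v)$},\\
1&\text{otherwise}.
\end{cases}
\]
By \eqref{split} and \eqref{mixed}, every pair $(k,v)$ under consideration satisfies
\[
1\le2^{3(\rho_\spl+\eta)j^2}\,\zeta^{-24\eta j^2}\cdot8^{-\Omega_\spl(k)}\prod_{p\le y}w_p(v).
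\]
So the number of remaining solutions is at most
\begin{equation}\label{product}
2^{3(\rho_\spl+\eta)j^2}\,\zeta^{-24\eta j^2}\Bigl(\sum_{k\le4^{T-t}}8^{-\Omega_\spl(k)}\Bigr)\Bigl(\sum_{\|v\|\le2^t}\ \prod_{p\le y}w_p(v)\Bigr).
\end{equation}

We estimate the sum over $v$ first. Let $1-a_p$ be the mean value of $w_p$. The form $G$ has at most six zeros in $\mathbb P^1(\mathbb F_p)$ for the primes which were not discarded, so $a_p\le6/p$. If $p$ is split, then $6-2s$ points are zeros of exactly one $G_i$, and $s$ points are zeros of exactly two. Hence
\[
a_p=\frac{\frac12(6-2s)+\frac34s}p+O(p^{-2})=\frac{3-s/4}p+O(p^{-2}).
\]
If $p$ is mixed, then $G$ has at least two zeros, so $a_p\ge2(1-\zeta)/p-O(p^{-2})$. Lemma \ref{brun} and \eqref{mertens} now give
\begin{equation}\label{sumv}
\sum_{\|v\|\le2^t}\ \prod_{p\le y}w_p(v)\ll4^t\exp\Bigl(-\bigl((3-\tfrac s4)\rho_\spl+2(1-\zeta)\rho_\mix\bigr)j^2\Bigr).
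\end{equation}

For the sum over $k$, put $\beta=\frac78\rho_\spl$ and $u=T-t+1$. We use \eqref{HR} and \eqref{mertens}, and then the inequality $\log y=e^{j^2}\le t$, to get
\begin{equation}\label{sumk}
\begin{split}
\sum_{k\le4^{T-t}}8^{-\Omega_\spl(k)}&\ll4^{T-t}\min(e^{j^2},u)^{-\beta}\\
&\le4^{T-t}e^{-\beta j^2}\max(1,t/u)^{7/8}.
\end{split}
\end{equation}

Substituting \eqref{sumv} and \eqref{sumk}, we see that \eqref{product} is
\[
\ll Ne^{-\gamma'j^2}\max(1,t/u)^{7/8},
\]
where
\[
\gamma'=\gamma-2\zeta\rho_\mix-3\eta\log2-24\eta\log(1/\zeta)\ge\gamma-0.004.
\]
By Lemma \ref{gamma}, $\gamma'>1.04$. Since $j^2=0.98\log t+O(\sqrt{\log t})$ and $1.04\cdot0.98>1.019$, we have $e^{-\gamma'j^2}\ll t^{-1.01}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{removal}]
It suffices to find a set $E'$ and a number $t_0$ such that, for every $N$,
\begin{enumerate}[(a)]
\item $|E'\cap[N]|\le\varepsilon N/2$;
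\item at most $\varepsilon N/2$ solutions of rank at least $t_0$ have all their entries in $[N]\setminus E'$.
\end{enumerate}
Indeed, let $E''$ consist of the largest entries of all solutions of rank at least $t_0$ that avoid $E'$. By (b), $|E''\cap[N]|\le\varepsilon N/2$. We take $E=E'\cup E''$, and choose $H$ so that every solution of height greater than $H$ has rank at least $t_0$.

Suppose first that $\Delta_1\Delta_2\Delta_3\ne0$. Let $E'$ be the set of integers which are abnormal at some scale $j\ge j_0$. By Theorem \ref{BC}, (a) holds if $j_0$ is large. Take $t_0\ge3$ with $0.98\log t_0\ge j_0^2$. If $T<t_0$, there is nothing to count in (b). Otherwise Lemma \ref{count} bounds the count by a constant times
\[
N\sum_{t=t_0}^Tt^{-1.01}\max\Bigl(1,\frac t{T-t+1}\Bigr)^{7/8}.
\]
The terms with $t\le(T+1)/2$ contribute $O(Nt_0^{-0.01})$. The others contribute
\[
\ll NT^{-1.01}\sum_{u=1}^T(T/u)^{7/8}\ll NT^{-0.01}\le Nt_0^{-0.01}.
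\]
So (b) holds if $t_0$ is large.

Suppose now that one of the discriminants, say $\Delta_1$, vanishes. Then $G_1=cL^2$ for a nonzero integer $c$ and a nonzero integral linear form $L$. The first entry $k|c|L(v)^2/g$ of a solution is divisible by the square of $|L(v)|/\gcd(L(v),D)$. Choose an integer $R\ge2/\varepsilon$, and let $E'$ be the set of integers divisible by $\ell^2$ for some $\ell>R$. Then (a) holds. A solution that avoids $E'$ has $|L(v)|\le DR$, which leaves $O(R2^t)$ vectors $v$ for rank $t$. By \eqref{range}, the count in (b) is $O(NR2^{-t_0})$. Again (b) holds if $t_0$ is large.
\end{proof}

\section{Dense sets without solutions}\label{den}

Let $Q_F(N)$ be the largest size of a free subset of $[N]$.

\begin{thm}\label{dense}
Suppose that $F$ is not exceptional.
\begin{enumerate}[(i)]
\item There exist $c>0$ and a free set $A\subset\N$ with $|A\cap[N]|\ge cN$ for every $N\in\N$.
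\item The ratio $Q_F(N)/N$ converges to a positive limit.
\item For every $\varepsilon>0$, some set of lower density at least $1-\varepsilon$ is a finite union of free sets.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Take $E$ and $H$ from Theorem \ref{removal} with $\varepsilon=\frac12$. Go through $\N\setminus E$ in increasing order, and put each number into $A$ unless this creates a solution in $A$. The resulting set is free.

A rejected number $n$ lies in a solution of height at most $H$ together with some $a\in A$ smaller than $n$. So $n/a$ is a quotient of two elements of $[H]$, and each $a$ accounts for at most $H^2$ rejections. Therefore $N/2\le(1+H^2)|A\cap[N]|$.

(ii) Let $Q_{F,H}(N)$ be the largest size of a subset of $[N]$ with no solution of height at most $H$. If $H$ corresponds to $\varepsilon$ in Theorem \ref{removal}, then
\begin{equation}\label{approx}
Q_{F,H}(N)-\varepsilon N\le Q_F(N)\le Q_{F,H}(N).
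\end{equation}
To see that $Q_{F,H}(N)/N$ converges, we use the decomposition of Graham, Spencer and Witsenhausen \cite{GSW77}. Let $S$ be the set of $H$-smooth numbers. The sets $rS$, with $r$ coprime to $H!$, partition $\N$, and every solution of height at most $H$ lies inside one of them.

Let $q(u)$ be the largest size of a subset of $S\cap[1,u]$ with no solution of height at most $H$. The increment $d(n)=q(n)-q(n-1)$ is $0$ or $1$, and it vanishes for $n\notin S$. Thus
\[
Q_{F,H}(N)=\sum_{\substack{r\le N\\ \gcd(r,H!)=1}}q(N/r)=\sum_{n\in S}d(n)\,\bigl|\{r\le N/n:\gcd(r,H!)=1\}\bigr|.
\]
Since $\sum_{n\in S}1/n<\infty$, dominated convergence gives
\[
\lim_{N\to\infty}\frac{Q_{F,H}(N)}N=\prod_{p\le H}\Bigl(1-\frac1p\Bigr)\sum_{n\in S}\frac{d(n)}n.
\]
By \eqref{approx}, the upper and lower limits of $Q_F(N)/N$ differ by at most $\varepsilon$. Hence they are equal, and by (i) they are positive.

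(iii) Take $E$ and $H$ from Theorem \ref{removal}. Color $n\in\N\setminus E$ by the residues of $v_p(n)$ modulo $H$, for all $p\le H$. A solution that avoids $E$ has height at most $H$ and has two distinct entries. For some $p\le H$, the exponents of $p$ in these two entries differ by a nonzero number of absolute value at most $\log_2H<H$. So the two entries have different colors.
\end{proof}

Taking $F=x_1^2+x_2^2-2x_3^2$, we obtain the answer to the problem of Gyarmati and Ruzsa.

\begin{cor}
There is $\alpha>0$ such that $Q(N)\sim\alpha N$. Moreover, there is a set $A\subset\N$ of positive lower density such that $\{n^2:n\in A\}$ contains no nontrivial three-term arithmetic progression.
\end{cor}

\begin{exam}
Theorem \ref{dense} applies to every equation $ax^2+by^2=(a+b)z^2$ with $a,b\in\N$. These are the diagonal equations that have solutions in every residue class to every modulus, because $x=y=z$ satisfies them. The theorem also applies to $a/x+b/y=c/z$ with $a,b,c\in\N$, for which all three discriminants are squares. In particular, the extremal density of a subset of $[N]$ with no solution of $1/x+1/y=1/z$ converges.
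\end{exam}

\begin{rem}
Higher degrees are easier. By a theorem of Heath-Brown \cite{HB02}, an absolutely irreducible plane curve of degree $d$ has $O_{d,\varepsilon}(B^{2/d+\varepsilon})$ rational points of height at most $B$. A curve which is irreducible over $\Q$ but not absolutely irreducible has finitely many rational points. In the first case with $d\ge3$, and in the second case, the reciprocals of the heights of the primitive solutions have a finite sum. The conclusion of Theorem \ref{removal} then holds with $E$ the set of largest entries of the solutions of height greater than $H$.

That conclusion is preserved under finite unions of curves. Hence Theorems \ref{removal} and \ref{dense} hold for every nonzero homogeneous polynomial in three variables that has neither a linear factor nor an exceptional quadratic factor over $\Q$.
\end{rem}

\section{Normal sets and multiplicatively large sets without solutions}\label{nor}

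Let $0<\delta<1$. We call $A\subset\N$ \emph{$\delta$-normal} if, for every finite $I\subset\N\cup\{0\}$, the set $\{n:n+I\subset A\}$ has density $\delta^{|I|}$. For $\delta=\frac12$ this is classical normality \cite[Theorem 3.1]{BDM20}. Recall that finite sets $\Phi_j\subset\N$ form a \emph{multiplicative F{\o}lner sequence} if $|n\Phi_j\cap\Phi_j|/|\Phi_j|\to1$ for every $n\in\N$. We write $A/n=\{k:kn\in A\}$.

\begin{thm}\label{transfer}
Suppose that $F$ is not exceptional, and let $0<\delta<1$. The following conditions are equivalent:
\begin{enumerate}
\item there is a free $\delta$-normal set;
\item there is a free set whose upper density along some multiplicative F{\o}lner sequence is at least $\delta$;
\item there is a random free set which contains each $n\in\N$ with probability $\delta$.
\end{enumerate}
\end{thm}

The implication (1)$\implies$(2) is a form of the transfer in \cite{BDM20}. The new part is (3)$\implies$(1). Like Fish's construction of a normal set without solutions of $xy=z$ \cite{Fi05}, it makes an independent random choice for each prime. What allows us to do so is the following consequence of Theorem \ref{removal}.

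\begin{lem}\label{largest}
Suppose that $F$ is not exceptional. There is a set $E_0$ of density zero such that, in every solution that avoids $E_0$, the three entries have the same largest prime factor.
\end{lem}

\begin{proof}
Let $E_j$ and $H_j$ be given by Theorem \ref{removal} for $\varepsilon=2^{-j}$. The set $S_j$ of $H_j$-smooth numbers has density zero. So we can choose $N_1<N_2<\cdots$ such that $|S_j\cap[N]|\le2^{-j}N$ whenever $N\ge N_j/H_j$. Put
\[
Z_j=(E_j\cap[N_{j+1}])\cup(S_j\cap[N_j/H_j,\infty)),\qquad E_0=[N_1]\cup\bigcup_{j\ge1}Z_j.
\]
Each $Z_j$ has density zero and satisfies $|Z_j\cap[N]|\le2^{1-j}N$ for all $N$. Hence $E_0$ has density zero.

Let $(kx_1,kx_2,kx_3)$ be a solution that avoids $E_0$, with $(x_1,x_2,x_3)$ primitive. Its largest entry lies in some interval $(N_j,N_{j+1}]$. The solution avoids $E_j$, so all $x_i$ are at most $H_j$, and $k\ge N_j/H_j$. If $k$ were $H_j$-smooth, the entries would lie in $Z_j$. So $P^+(k)>H_j$, and $P^+(k)$ is the largest prime factor of each entry.
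\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
(1)$\implies$(2). Let $A$ be free and $\delta$-normal. For $n,L\in\N$ we have
\[
\lim_{N\to\infty}\frac1N\sum_{m\le N}\Bigl(\frac1L\sum_{l=1}^L\one_A(m+ln)-\delta\Bigr)^2=\frac{\delta(1-\delta)}L.
\]
Restrict $m$ to the multiples of $n$ and apply the Cauchy--Schwarz inequality. This shows that the upper and lower densities of $A/n$ are within $\sqrt{n/L}$ of $\delta$. Hence $A/n$ has density $\delta$.

Let $(\Phi_j)$ be a multiplicative F{\o}lner sequence. The average of $|A\cap k\Phi_j|/|\Phi_j|$ over $k\le N$ tends to $\delta$ as $N\to\infty$. So for some $k_j$ this ratio is at least $\delta-1/j$. The F{\o}lner sequence $(k_j\Phi_j)$ witnesses (2).

(2)$\implies$(3). After passing to a subsequence, we may assume that a free set $B$ has density $\delta'\ge\delta$ along a multiplicative F{\o}lner sequence $(\Phi_j)$. Choose $k$ uniformly from $\Phi_j$ and consider the free set $B/k$. Its law is a probability measure on $\{0,1\}^\N$. Let $\nu$ be a weak-star limit point of these measures.

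The free sets form a closed subset of $\{0,1\}^\N$, so they carry $\nu$. By the F{\o}lner property, each $n$ belongs to a $\nu$-random set with probability $\delta'$. Retaining each element independently with probability $\delta/\delta'$, we obtain (3).

(3)$\implies$(1). Take independent copies $R_p$ of the random free set, one for each prime $p$, and put
\[
A'=\{n\ge2:n\in R_{P^+(n)}\},\qquad A=A'\setminus E_0.
\]
By Lemma \ref{largest}, a solution in $A$ would lie in a single $R_p$. So $A$ is free. Since $E_0$ has density zero, it remains to prove that $A'$ is almost surely $\delta$-normal.

Fix $L\in\N$ and $I\subset\{0,\dots,L\}$. Let $X_n$ be the indicator of the event $n+I\subset A'$. For all $n$ outside a set of density zero, the primes $P^+(n+i)$, $i\in I$, exceed $L$. They are then distinct, so $\mathbb EX_n=\delta^{|I|}$.

The variables $X_n$ and $X_{n'}$ are independent unless $P^+(n+i)=P^+(n'+i')$ for some $i,i'\in I$. We claim that, uniformly in $p$,
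\[
|\{n\le2N:P^+(n)=p\}|\ll N/(\log N)^2.
\]
This is clear if $p>(\log N)^2$. For smaller $p$, the left side is at most
\[
\sum_{P^+(n)\le(\log N)^2}\Bigl(\frac{2N}n\Bigr)^{3/4}=(2N)^{3/4}\prod_{p'\le(\log N)^2}\frac1{1-p'^{-3/4}}\le N^{3/4+o(1)},
\]
where $p'$ runs over primes. This proves the claim.

It follows that the variance of $\frac1N\sum_{n\le N}X_n$ is $O_L((\log N)^{-2})$. For each $l\in\N$ this bound is summable along $N=\lfloor(1+1/l)^h\rfloor$, $h\in\N$. By Chebyshev's inequality and the Borel--Cantelli lemma, the averages almost surely tend to $\delta^{|I|}$ along all these sequences. Since $0\le X_n\le1$, letting $l\to\infty$ gives convergence along all $N$. There are only countably many sets $I$, so $A'$ is almost surely $\delta$-normal.
\end{proof}

\begin{cor}
\begin{enumerate}[(i)]
\item There is a classical normal set with no solution of $x^2+y^2=4z^2$.
\item There is a $\frac13$-normal set with no Pythagorean triple.
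\end{enumerate}
\end{cor}

\begin{proof}
In both cases we verify condition (3) of Theorem \ref{transfer}.

(i) Suppose that $x^2+y^2=4z^2$. If $v_2(x)=v_2(y)$, then $v_2(x^2+y^2)$ is odd, which is impossible. So $\min(v_2(x),v_2(y))=v_2(z)+1$. Hence the set $\{n:v_2(n)\equiv\xi\pmod2\}$ is free for $\xi=0,1$. Choose $\xi$ by tossing a fair coin.

(ii) Choose $\xi$ uniformly from $\mathbb R/\Z$ and take $\{n:n^2\xi\in(\frac13,\frac23)\}$. This set is free, because the arc $(\frac13,\frac23)$ is sum-free. It contains each $n$ with probability $\frac13$.\footnote{This is the argument of Erd\H os for sum-free sets \cite{Er65}. Its use for Pythagorean triples is attributed to Bergelson in \cite{FKM25}.}
\end{proof}

Two questions remain. For an exceptional form, the number $\gamma$ of Lemma \ref{gamma} equals $0.897\ldots$, and the sum in the proof of Theorem \ref{removal} diverges. The equation below is exceptional, with all three discriminants equal to $5$, and it is satisfied by $x=y=z$.

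\begin{ques}
Does every set of positive upper density contain a solution of
\[
x^2+y^2+z^2+3xy=3z(x+y)
\]
with $x,y,z$ not all equal?
\end{ques}

By Theorem \ref{transfer}, our second question is equivalent to asking whether \eqref{GR} has a nontrivial solution in every set of positive multiplicative density. A positive answer would therefore imply the partition conjecture of Gyarmati and Ruzsa.

\begin{ques}
Does every $\delta$-normal set, for every $0<\delta<1$, contain a nontrivial solution of $x^2+y^2=2z^2$?
\end{ques}

\begin{thebibliography}{FKM25}

\bibitem[BDM20]{BDM20}
V. Bergelson, T. Downarowicz and M. Misiurewicz, \emph{A fresh look at the notion of normality}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{21} (2020), 27--88. Statement numbers refer to arXiv:2004.05058.

\bibitem[BP17]{BP17}
T. D. Browning and S. M. Prendiville, \emph{A transference approach to a Roth-type theorem in the squares}, Int. Math. Res. Not. (2017), no.~7, 2219--2248.

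\bibitem[Er46]{Er46}
P. Erd\H os, \emph{On the distribution function of additive functions}, Ann. of Math. (2) \textbf{47} (1946), 1--20.

\bibitem[Er65]{Er65}
P. Erd\H os, \emph{Extremal problems in number theory}, Proc. Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965, 181--189.

\bibitem[Fi05]{Fi05}
A. Fish, \emph{Random Liouville functions and normal sets}, Acta Arith. \textbf{120} (2005), 191--196.

\bibitem[Fr24]{Fr24}
N. Frantzikinakis, \emph{Partition regularity of homogeneous quadratics: Current trends and challenges}, arXiv:2411.17523.

\bibitem[FKM24]{FKM24}
N. Frantzikinakis, O. Klurman and J. Moreira, \emph{Partition regularity of generalized Pythagorean pairs}, arXiv:2407.08360.

\bibitem[FKM25]{FKM25}
N. Frantzikinakis, O. Klurman and J. Moreira, \emph{Partition regularity of Pythagorean pairs}, Forum Math. Pi \textbf{13} (2025), e5; corrected version arXiv:2309.10636.

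\bibitem[GSW77]{GSW77}
R. L. Graham, J. H. Spencer and H. S. Witsenhausen, \emph{On extremal density theorems for linear forms}, in: Number Theory and Algebra, Academic Press, 1977, 103--109.

\bibitem[GR12]{GR12}
K. Gyarmati and I. Z. Ruzsa, \emph{A set of squares without arithmetic progressions}, Acta Arith. \textbf{155} (2012), 109--115.

\bibitem[HT88]{HT88}
R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem[HB02]{HB02}
D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem[Le26]{Le26}
J. Leng, \emph{A new proof of two-color partition regularity of Pythagorean triples}, arXiv:2609.34676.

\bibitem[Ro53]{Ro53}
K. F. Roth, \emph{On certain sets of integers}, J. London Math. Soc. \textbf{28} (1953), 104--109.

\bibitem[Te15]{Te15}
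G. Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Graduate Studies in Mathematics 163, Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
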